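# Couette–Poiseuille Flow with Robin Boundary Condition: travelling waves with large drag

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Navier–Stokes equations between flat sliding walls, with viscosity $\nu$, friction factor $\alpha\ge0$ and a constant pressure gradient of order $\nu$. The laminar flow dissipates energy at a rate of order $\nu$. For an open and dense set of horizontal pressure gradients, we construct exact travelling waves that dissipate at a rate at least of order $\nu/(\alpha+\nu^{1/2})$. For non-slip walls this exceeds the laminar rate by a factor $\mathrm{Re}^{1/2}$. For $\nu^{1/2}\le\alpha\le1$ it is, up to a constant, the largest rate that any solution can sustain. The proof uses no computer assistance.

## 1. Introduction

Consider an incompressible fluid in the channel $|y|<1$, driven by the walls and by a constant pressure gradient:

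$$
\begin{cases}
\partial_tu+u\cdot\nabla u-\nu\Delta u+\nabla p=-2\nu\gamma e_1,\qquad \nabla\cdot u=0,\\
u^2=0,\qquad \alpha\partial_nu^1+u^1=\pm(1+\alpha)\quad\text{on } y=\pm1 .
\end{cases}\tag{1.1}
$$

Here $\nu=\mathrm{Re}^{-1}$, $n$ is the outer normal, and $\alpha\ge0$ is the *friction factor*; $\alpha=0$ is the non-slip condition. The functions $u,p$ are periodic in $x$. All integrals in $x$ are averages over a period, and we write $f_0=\int f\,dx$, $f_{\neq}=f-f_0$. The laminar solution is

$$u_{\rm lam}=(U-2\alpha\gamma)e_1,\qquad U(y)=y+\gamma(y^2-1),$$

which is Couette flow when $\gamma=0$. The *drag* on each wall, the *flux* and the *dissipation* are

$$\tau_\pm=\nu\,\partial_yu^1_0(\pm1),\qquad \Phi=\int u^1,\qquad \mathcal E=\nu\int|\nabla u|^2+\nu\alpha\int_{|y|=1}|\partial_yu^1|^2 .$$

For a travelling wave, the energy balance reads

$$\mathcal E=(1+\alpha)(\tau_++\tau_-)-2\nu\gamma\Phi. \tag{1.2}$$

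Transition in a shear flow matters because it raises the drag far above the laminar value $O(\nu)$. Whether the equations have permanent motions with such drag is therefore a basic question. We sort the related results into three groups.

- **Stability thresholds.** Two-dimensional Couette flow attracts smooth perturbations of size $\epsilon\nu^{1/2}$ between non-slip walls [5]. He, Niu and Zhao [14] reach $\epsilon\nu^{1/3}$ for each fixed $\alpha>0$, and ask how the dynamics changes as $\alpha$ decreases to zero.
- **Upper bounds.** For non-slip Couette flow, the mean dissipation of any solution is $O(1)$ [7]. For $0<\alpha\le1$ the energy inequality gives $O(\nu/\alpha)$. These bounds do not show that any solution exceeds the laminar order.
- **Non-laminar solutions.** Many have been computed, starting with [19] for Couette flow. Formal theories of nonlinear critical layers [2, 13, 23] predict travelling waves, in particular for Couette–Poiseuille flow [6, 16, 17]. Rigorous constructions are recent; see [18] for plane Poiseuille flow and [22] for pipe flow at fixed Reynolds numbers. Closest to our question, Bian, Grenier, Iooss and Yang [4] give a computer-assisted construction of three-dimensional steady states near Couette flow for all small $\nu$. Their dissipation is $1+O(\nu^{1/2})$ times the laminar one.

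To our knowledge, no solutions of (1.1), in two or three dimensions, have been proved to sustain a dissipation larger than the laminar one by an unbounded factor. We obtain the factor $(\alpha+\nu^{1/2})^{-1}$. Let $r_*>0$ solve $r_*\tanh r_*=1$, and set

$$\gamma_*=\tfrac12\sinh r_*=0.7544\ldots$$

**Theorem 1.1.** *Let $|\gamma|>\gamma_*$ and $\epsilon>0$. There are $C,\nu_0,\alpha_0>0$ such that, for all $0<\nu\le\nu_0$ and $0\le\alpha\le\alpha_0$, system (1.1) has a smooth travelling wave with period in $[C^{-1},C]$ satisfying*

$$\|u-u_{\rm lam}\|_{L^\infty}\le\epsilon,\qquad \|u^2\|_{L^2}\ge C^{-1},$$

$$\frac{C^{-1}\nu}{\alpha+\nu^{1/2}}\le\tau_+,\ \tau_-,\ \mathcal E\le\frac{C\nu}{\alpha+\nu^{1/2}}.$$

*The same holds if the flux of $u_{\rm lam}$ is prescribed in place of the pressure gradient.*

In three dimensions, replace $\gamma e_1$ by a horizontal vector $\Gamma=\gamma_1e_1+\gamma_3e_3$. Impose $\alpha\partial_nu^h+u^h=\pm(1+\alpha)e_1$ on the horizontal velocity $u^h$, and replace $u^1$ by $u^h$ in $\mathcal E$. Let $\mathcal E_{\max}$ be the supremum of $\mathcal E$ over smooth travelling waves with arbitrary horizontal periods, the laminar flow included.

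**Theorem 1.2.** *Suppose that $\Gamma$ does not lie on the segment $\{\gamma e_1:|\gamma|\le\gamma_*\}$. There is $C=C(\Gamma)$ such that*

$$\mathcal E_{\max}\ge\frac{C^{-1}\nu}{\alpha+\nu^{1/2}}\qquad\text{for all }0<\nu\le1,\ 0\le\alpha\le1 .$$

*For $0<\alpha\le1$, the long-time average of $\mathcal E$ along any horizontally periodic solution obeying the energy inequality is at most $C\nu/\alpha$. Hence the maximal dissipation has exact order $\nu/\alpha$ when $\nu^{1/2}\le\alpha\le1$.*

**Remark 1.3.** Take $\alpha=0$ and $\gamma=3/2$, with prescribed flux. In the frame of the lower wall the flux is zero, so the moving wall supplies all the energy. This is the flow of the experiments [15]. Computations indicate that it is linearly stable at every Reynolds number [15, 20]; we do not use this.

**Remark 1.4.** For $\alpha=0$ and $\Gamma=\gamma_3e_3$ with $|\gamma_3|\le1$, the proof gives $\mathcal E_{\max}\ge C^{-1}|\gamma_3|^{5/2}\nu^{1/2}$ with an absolute constant. So any spanwise pressure gradient much larger than $\nu^{6/5}$ in this range, added to Couette flow, makes the dissipation ratio unbounded.

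**Remark 1.5.** Exact Couette flow, $\Gamma=0$, is not covered; see [21] for numerical evidence on the two-dimensional case. The period is selected by the construction. We claim neither stability of the waves nor optimality of the lower bound when $\alpha\ll\nu^{1/2}$.

The next section describes the argument and reduces both theorems to three propositions.

## 2. Outline

### 2.1. Strategy

A wave of amplitude $a$ whose speed lies between the wall speeds creates an oscillating layer on each wall. Each layer dissipates at a rate of order $a^2\nu/(\alpha+\nu^{1/2})$. The wave gains momentum at the faster wall and loses it at the slower one. If the two exchanges balance, it persists and carries momentum across the channel. There are three difficulties.

- a) The amplitude must be independent of $\nu$, so the critical layer is fully nonlinear.
- b) The wall layers are nonlinear too, and must be controlled uniformly in $\alpha/\nu^{1/2}$.
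- c) The dispersion relation and the momentum balance must hold exactly.

We address them as follows.

- a) We split the vorticity into two scalars transported by the same velocity. The interior one is bounded in $H^1$, which permits a compactness argument.
- b) The other scalar decays exponentially across streamlines. This reduces its study to the Oseen system.
- c) We treat the speed and the wavenumber as unknowns in a Leray–Schauder degree argument.

Several ideas are borrowed. The absence of a phase jump across a nonlinear critical layer goes back to [2, 13], and the balance with viscous wall layers to the formal works [6, 16, 17, 23]. Constancy of the vorticity inside an eddy is the Prandtl–Batchelor principle [1]. Testing with first integrals is standard for large drifts [3]. The multiplier $\partial_x$ near a moving wall appears in [11, 12]; see also [10] for periodic wall layers.

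### 2.2. Neutral modes

The symmetry $(x,y,u)\mapsto(-x,-y,-u)$ reverses the sign of $\gamma$. We therefore fix the given value $\gamma_0>\gamma_*$ and let $\gamma$ vary near it. For $|c|<1$, the function $U-c$ has a single zero $y_c$ in $[-1,1]$, and this zero is simple. On $H^1_0(-1,1)$ define

$$Q_{s,\xi}(f)=\int(f'^2+\xi^2f^2)\,dy+s\,\mathrm{p.v.}\!\int\frac{2\gamma f^2}{U-c}\,dy .$$

Let $\Lambda(\gamma,c)$ be the lowest eigenvalue of $Q_{1,0}$.

**Proposition 2.1.** *There are $-1<c_1<0<c_2<1$, $\kappa>0$ and a nonzero $\rho\in C_c^\infty(-1,1)$, $\rho\ge0$, with the following properties on*

$$\mathcal P=\{\mathbf p=(\gamma,c,k):\ |\gamma-\gamma_0|\le\kappa,\ c_1\le c\le c_2,\ k>0,\ |k^2+\Lambda|\le\kappa\}.$$

1. *The coordinates $(\gamma,c,k^2+\Lambda)$ identify $\mathcal P$ homeomorphically with a closed box, and $y_c\notin\operatorname{supp}\rho$.*
2. *For $0\le s\le1$, the form $Q_{s,nk}$ is coercive on $H_0^1$ if $n\ge2$, and on $\{\int\rho f=0\}$ if $n=1$. Let $\varphi=\varphi_{s,\mathbf p}$ minimize $Q_{s,k}$ under $\int\rho\varphi=1$, with minimum $\ell$. Then $\varphi\in H^1_0$, $\varphi'(\pm1)$ and $\ell$ are continuous in $(s,\mathbf p)$.*
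3. *If $s=1$ and $k^2+\Lambda=\pm\kappa$, then $\pm\ell>0$.*
4. *If $s=1$, then $\varphi'(\pm1)\ne0$, and*

$$\mathfrak m=\frac{\varphi'(1)^2}{\sqrt{1-c}}-\frac{\varphi'(-1)^2}{\sqrt{1+c}}$$

*is negative for $c=c_1$ and positive for $c=c_2$.*

### 2.3. Decomposition

Let $\Omega=(\mathbb R/\frac{2\pi}k\mathbb Z)\times(-1,1)$ and $\nabla^\perp=(\partial_y,-\partial_x)$. Spaces with different $k$ are identified by rescaling $x$. The unknown consists of an interior part $\phi$ and a boundary corrector $\psi$, in

$$X=\{(\phi,\psi)\in H^3(\Omega)^2:\ \phi_{\neq}=\psi_{\neq}=0\text{ on }\partial\Omega,\ \ \phi_0(0)=\psi_0(0)=\psi_0'(0)=\psi_0''(0)=0\}.$$

For an amplitude $a>0$ and a homotopy parameter $s\in[0,1]$, put

$$\Psi=\int_0^y(U-c)+s(\phi+\psi),\qquad b=\nabla^\perp\Psi,\qquad w=\nabla^\perp\psi,\qquad\omega=\Delta\psi .$$

We consider the following system, with real multipliers $\lambda,\mu$:

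$$b\cdot\nabla\zeta=\nu\Delta\zeta,\qquad \zeta_{\neq}=0,\quad \zeta_0'=2\gamma\ \text{ on }\partial\Omega,\tag{2.1}$$

$$\Delta\phi=\zeta-U'-\rho(y)(\lambda\cos kx+\mu\sin kx),\qquad\int\rho\,\phi\,e^{ikx}=\frac{sa}2,\tag{2.2}$$

$$b\cdot\nabla\omega=\nu\Delta\omega,\qquad \omega_0'=0\ \text{ on }\partial\Omega,\tag{2.3}$$

$$(1+\alpha\partial_n)\partial_y(\phi+\psi)=0\ \text{ on }\partial\Omega .\tag{2.4}$$

Suppose that $s=1$ and $\lambda=\mu=0$. Then $\Theta:=\zeta+\omega$ equals $\Delta\Psi$, so $b\cdot\nabla b-\nu\Delta b$ is curl free. Its first component has mean $-2\nu\gamma$ on the walls. Consequently

$$u=b(x-c't,y)+c'e_1,\qquad c'=c-2\alpha\gamma,\tag{2.5}$$

solves (1.1), and $u-u_{\rm lam}$ is a translate of $\nabla^\perp(\phi+\psi)$.

We write (2.1)–(2.4) as a fixed point problem. Let $\mathcal V=\{f\in H^1:f_{\neq}=0\text{ on }\partial\Omega\}$. The weak form of (2.1) is

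$$\int(b\cdot\nabla\zeta)f+\nu\int\nabla(\zeta-U')\cdot\nabla f=0\qquad(f\in\mathcal V).\tag{2.6}$$

Given $(\phi,\psi)\in X$, define $(\phi^*,\psi^*)=T_{s,\mathbf p}(\phi,\psi)\in X$ in four steps.

1. Solve (2.6) by Lax–Milgram. This gives $\zeta\in H^2$ up to a constant.
2. Obtain $\phi^*_{\neq}$, $\lambda$, $\mu$ and $(\phi_0^*)'''$ from (2.2). This is possible because $\int\rho\,(k^2-\partial_y^2)^{-1}\rho>0$.
3. Solve the Stokes problem $\nu\Delta^2\psi^*_{\neq}=(b\cdot\nabla\omega)_{\neq}$, with the nonzero modes of (2.4) for $\phi^*+\psi^*$. Set $\nu(\psi_0^*)'''=(b^2\omega)_0$.
4. Use the zero mode of (2.4) to fix the two remaining constants in $(\phi_0^*)'$, and hence the constant in $\zeta$.

For fixed $\nu,\alpha$, the map $T$ is jointly continuous and sends bounded sets to bounded sets of $H^4\times H^4$. It is therefore compact. Its fixed points are the solutions of (2.1)–(2.4), and they are smooth by elliptic regularity. The map $T_{0,\mathbf p}$ is linear.

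### 2.4. A priori bounds

Let $\delta=\nu^{1/2}$ and $d=1-|y|$. We measure the corrector by

$$N=N(w)=\delta^{-1/2}\|\partial_xw\|+\delta^{3/2}\|\nabla\omega\|,$$

where $\|\cdot\|$ is the $L^2$ norm. The corrector is driven by the slip velocities $g_\pm=\partial_y\phi_{\neq}(\cdot,\pm1)$. We write

$$[f]=\|f\|_{H^1_x}+\delta\|f\|_{H_x^{3/2}},\qquad [g]=[g_+]+[g_-],$$

$$\mathcal D_\pm^2=\int_{\pm y>0}\omega^2+\alpha\int_{y=\pm1}\omega^2,\qquad \delta_\pm=\sqrt{\frac{\nu}{2k(1\mp c)}},\qquad R_\pm=\frac{\alpha+\delta_\pm}{(\alpha+\delta_\pm)^2+\delta_\pm^2}.$$

Note that $R_\pm\approx(\alpha+\delta)^{-1}$.

**Proposition 2.2.** *Let $(\phi,\psi)$ solve (2.1)–(2.4), with $\|\phi\|_{H^3}\le\epsilon$ and $\|w\|_{L^\infty}+N\le\epsilon$. If $\epsilon$ and $\nu$ are small, then for all $\alpha\ge0$ and $d_0>0$,*

$$\|w\|_{L^\infty}+N+\alpha|\omega_0(\pm1)|\lesssim[g],\qquad\|\psi\|_{H^1}\lesssim\delta^{1/2},\qquad\|\omega\|_{L^2(d>d_0)}\le C(d_0).\tag{2.7}$$

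*Given $\eta>0$, if $\epsilon$ and $\nu$ are small depending on $\eta$, then for every $A\in\mathbb R$,*

$$(\alpha+\delta)^{1/2}\Big|\mathcal D_\pm-|A|\sqrt{R_\pm/2}\Big|\le C[g_\pm-A\cos kx]+\eta([g]+|A|).\tag{2.8}$$

Fix a small $\epsilon$, let $K=1+\sup_{s,\mathbf p}\|\varphi\|_{L^\infty}$, and set

$$\mathcal O=\{\|\phi\|_{H^3}<\epsilon,\quad\|w\|_{L^\infty}+N<\epsilon,\quad\|\phi_{\neq}\|_{L^\infty}<Ka\}.$$

This is a bounded neighbourhood of $0$ in $X$. In the next statement, $o(1)$ denotes a quantity $q$ with $\lim_{a\to0}\limsup_{\nu+\alpha\to0}\sup|q|=0$. The supremum runs over $s$, $\mathbf p$ and all solutions in $\overline{\mathcal O}$.

**Proposition 2.3.** *Solutions of (2.1)–(2.4) in $\overline{\mathcal O}$ satisfy*

$$\|\phi\|_{H^3}+\|w\|_{L^\infty}+N=o(1),\qquad\|a^{-1}\phi_{\neq}-s\varphi\cos kx\|_{L^\infty}+|a^{-1}\lambda-s\ell|=o(1).\tag{2.9}$$

*If $s=1$, then also*

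$$\Theta_0(\pm1)=\frac{a^2R_\pm}{2(1\mp c)}\big(\varphi'(\pm1)^2+o(1)\big).\tag{2.10}$$

### 2.5. Proof of Theorem 1.1

**Step #1: Signs on the faces of $\mathcal P$.** Choose $a$ small, and then $\nu+\alpha$ small. By (2.9), there is no fixed point on $\partial\mathcal O$ for any $s$ and $\mathbf p$. Define the continuous map

$$G=\Big(\gamma-\gamma_0,\ \ (\phi_0+\psi_0)''\big|_{-1}^{1},\ \ \lambda\Big),$$

where $\lambda$ is computed as in the definition of $T_{1,\mathbf p}$. For prescribed flux, replace the first component by

$$G_1=(\tfrac43+4\alpha)(\gamma-\gamma_0)-(\phi_0+\psi_0)\big|_{-1}^1,$$

which is the prescribed flux minus the flux of (2.5).

We claim that, at fixed points with $s=1$, each $G_j$ is negative on the $j$-th lower face of the box and positive on the opposite face. For $G_1$ and $G_3$ this follows from (2.9) and Proposition 2.1(3). Next, $G_2=\Theta_0(1)-\Theta_0(-1)-4\gamma$, and

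$$\frac{R_\pm}{1\mp c}=\sqrt{\frac{2k}{\nu}}\,\frac1{\sqrt{1\mp c}}\,\frac{t_\pm}{1+t_\pm^2},\qquad t_\pm=1+\frac\alpha{\delta_\pm}.$$

The function $t/(1+t^2)$ decreases on $[1,\infty)$. We have $t_+\le t_-$ if $c>0$, and the reverse if $c<0$. By (2.10) and Proposition 2.1(4), $\Theta_0(1)-\Theta_0(-1)$ has the required sign on $c=c_1,c_2$. Its size there is at least of order $a^2/(\alpha+\delta)$, which dominates $4\gamma$.

**Step #2: Degree.** We use the homotopy invariance of the Leray–Schauder degree [8]. Let $\mathbf p_0$ be the centre of the box, and consider

$$(z,\mathbf p)\mapsto(z-T_{1,\mathbf p}z,\ G)\qquad\text{on }\{z\in\mathcal O,\ \mathbf p\in\operatorname{int}\mathcal P\}.$$

First deform $G$ linearly to $\mathbf p-\mathbf p_0$, in box coordinates. Then decrease $s$ to $0$. Finally deform $T_{0,\mathbf p}$ to $T_{0,\mathbf p_0}$. By Step #1, no zero meets the boundary.

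The linear map $I-T_{0,\mathbf p_0}$ is injective, since it has no zero on $\partial\mathcal O$. So the degree is $\pm1$, and there is a solution with $s=1$ and $G=0$.

**Step #3: The multiplier $\mu$ vanishes.** Averaging (2.1) and (2.3) in $x$ gives $(b^2\Theta)_0=\nu(\Theta_0'-2\gamma)$. Also $\int b^2\Delta\Psi=0$. Since $\lambda=0$, it follows from (2.2) and (2.7) that

$$0=\nu G_2=\int b^2\Theta=\mu k\int\rho\Psi\cos kx=\mu k\big(a/2+O(\delta^{1/2})\big).$$

Thus $\mu=0$, and (2.5) solves (1.1). We have $\|u-u_{\rm lam}\|_{L^\infty}\lesssim\epsilon$, and the same integral shows that $\|u^2\|\gtrsim a$. Since $\tau_\pm=\nu\Theta_0(\pm1)$ and $a$ is now fixed, (2.10) and (1.2) give the remaining bounds. $\square$

### 2.6. Proof of Theorem 1.2

The laminar flow has $\mathcal E\ge2\nu$. This gives the lower bound whenever $\nu+\alpha$ is not small. If $\gamma_3=0$, the remaining range is covered by Theorem 1.1.

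If $\gamma_3\ne0$, choose a horizontal unit vector $e\perp\Gamma-e_1$ such that

$$\sigma:=e\cdot e_1=e\cdot\Gamma=|\gamma_3|/|\Gamma-e_1|>0.$$

Let $u$ be the wave of Theorem 1.1 for $\gamma=1$ and viscosity $\nu/\sigma$. With $\xi$ the coordinate along $e$, the field $\sigma u(\sigma t,\xi,y)$ solves the equations for the components along $e$ and $e_2$. In the frame of the wave, the third component $q(\xi,y)$ must solve

$$\sigma b\cdot\nabla q-\nu\Delta q=-2\nu\,\Gamma\cdot e^\perp$$

with its Robin condition. This linear problem is coercive and has a smooth solution. The first two components alone give

$$\mathcal E\gtrsim\frac{\sigma^2\nu}{\alpha+(\nu/\sigma)^{1/2}}$$

with an absolute constant. This proves the lower bound and Remark 1.4.

For $0<\alpha\le1$, the energy inequality gives

$$\frac12\frac d{dt}\|u\|^2+\nu\|\nabla u\|^2+\frac\nu\alpha\|u\|^2_{L^2(|y|=1)}\le\frac{C\nu}\alpha\|u\|_{L^2(|y|=1)}+C\nu\|u\|.$$

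Since $\|u\|\lesssim\|\nabla u\|+\|u\|_{L^2(|y|=1)}$, the two positive terms on the left have long-time average at most $C\nu/\alpha$. The wall term in $\mathcal E$ equals $\frac\nu\alpha\int_{|y|=1}|u^h\mp(1+\alpha)e_1|^2$, so the upper bound follows. $\square$

### 2.7. Notations

- $A\lesssim B$ means $A\le CB$ with $C$ independent of $\nu,\alpha,a,s,\mathbf p$ and of small $\epsilon$. We write $A\approx B$ if also $B\lesssim A$.
- $\operatorname{curl}F=\partial_yF^1-\partial_xF^2$, so that $\operatorname{curl}\nabla^\perp=\Delta$.
- $f_\xi$, for $\xi\in k\mathbb Z$, denotes a Fourier coefficient in $x$.

## 3. Interior Neutral Modes

In this section we prove Proposition 2.1.

**Step #1: Continuity.** Write $U-c=\gamma(y-y_c)(y-\tilde y_c)$ with $\tilde y_c<-1$, and set

$$D=y_c-\tilde y_c,\qquad L(y)=\log\Big|\frac{y-y_c}{y-\tilde y_c}\Big|.$$

The principal value term in $Q_{1,0}$ equals $-\frac2D\int L\,(f^2)'$. Hence it is bounded by $C\|f\|^{1/2}\|f'\|^{3/2}$. For $\gamma>1/2$, the function $L/D\in L^2$ is continuous in $(\gamma,c)$ up to $c=\pm1$. So $Q_{1,0}$ is a continuous family of compact perturbations of the Dirichlet form. In particular $\Lambda$ is continuous, and bounded as $c$ ranges over $(-1,1)$.

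**Step #2: The sign of $\Lambda$.** If $f\neq0$ and $f(y_c)=0$, integration by parts gives

$$Q_{1,0}(f)=\int\Big(f'-\frac{U'f}{U-c}\Big)^2>0 .$$

The inequality is strict because $U-c\ne0$ at the walls. Thus the second eigenvalue is positive. If $\Lambda\le0$, then $\Lambda$ is simple, and its eigenfunction $\varphi$ does not vanish at $y_c$. Since $|\varphi|$ is also a minimizer, we may take $\varphi\ge0$. Uniqueness for the ODE on each side of $y_c$ then gives $\varphi>0$ in $(-1,1)$ and $\varphi'(\pm1)\ne0$.

The function

$$J=-\frac1{\gamma^2D^2}\Big(\frac1{y-y_c}+\frac1{y-\tilde y_c}+\frac{2L}D\Big)$$

satisfies $J'=(U-c)^{-2}$ away from $y_c$. Put

$$I(c)=J(1)-J(-1),\qquad \varphi_*=-(U-c)(J-J(\pm1))\quad\text{for }\pm(y-y_c)>0.$$

Then $\varphi_*\in H^1_0$ and $\varphi_*(y_c)=1/(\gamma D)$. On both sides of $y_c$ we have $\varphi_*''=2\gamma\varphi_*/(U-c)$. Integrating by parts outside a shrinking symmetric interval about $y_c$ gives, for the associated bilinear form,

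$$Q_{1,0}(\varphi_*,f)=-\gamma D\,I(c)\,f(y_c).$$

Therefore $\Lambda<0$ if $I>0$. If $I=0$, then $\Lambda=0$ with eigenfunction $\varphi_*$.

At $c=0$ we have $y_c\tilde y_c=-1$ and $D=2r$, where $r=\sqrt{1+1/(4\gamma^2)}$. Substitution gives

$$I(0)=\frac2{\gamma^2D^3}\Big(\log\frac{r+1}{r-1}-2r\Big).$$

This is positive exactly when $r\tanh r<1$, that is, when $\gamma>\gamma_*$.

**Step #3: Choice of $c_1,c_2$.** Let $\gamma=\gamma_0$, and let $(c_-,c_+)$ be the component of $\{I>0\}$ containing $0$. Since $I\to-\infty$ as $c\to1$, we have $c_+<1$. In this step $\mathfrak m$ is evaluated on the ground state, normalized by $\varphi(y_c)=1$. It is continuous in $c$, because the eigenvalue is simple and the equation is regular near the walls.

At a zero of $I$ we have $|\varphi_*'(\pm1)|=(1\mp c)^{-1}$, so $\mathfrak m$ has the sign of $c$. This provides $c_2$ close to $c_+$. It also provides $c_1$ if $c_->-1$.

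Suppose that $c_-=-1$, and let $c\downarrow-1$ with $k^2=-\Lambda$. On $(y_c,1)$ the function $\varphi$ is convex, so $|\varphi'(1)|\le(1-y_c)^{-1}$ stays bounded. On $(-1,y_c)$ we have $\varphi''\le k^2\varphi$, so $\varphi'(-1)\ge k/\sinh2k$. Since $k$ is bounded, $\mathfrak m\to-\infty$. This provides $c_1$ in the remaining case.

**Step #4: Conclusion.** Choose $\rho$ with support away from $\{y_c:c_1\le c\le c_2\}$. When $k^2=-\Lambda$, the form $Q_{1,k}$ is nonnegative, and its kernel is spanned by a positive function. This gives the coercivity in (2) for $s=1$. It holds for all $s$ because $Q_{s,\xi}=sQ_{1,\xi}+(1-s)Q_{0,\xi}$.

At $s=1$ and $k^2=-\Lambda$, the constrained minimizer is a multiple of the ground state. So (1), (2) and (4) follow by continuity if $\kappa$ is small. If $k^2+\Lambda>0$, then $Q_{1,k}$ is positive and $\ell>0$. If $k^2+\Lambda<0$, testing with the ground state gives $\ell<0$. $\square$

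## 4. Boundary Correctors

In this section we prove Proposition 2.2, whose hypotheses are assumed throughout. For small $\epsilon$, we have $|\partial_y\Psi|\approx1$ and $|\nabla\Psi|\lesssim1$ in a fixed neighbourhood of each wall. There we put $h=|\Psi-\Psi|_{y=\pm1}|$, so that $h\approx d$ and $b\cdot\nabla h=0$. Fix $h_*>0$ so that the two regions $\{h\le h_*\}$ lie in these neighbourhoods and avoid $\operatorname{supp}\rho$.

### 4.1. Localization

**Lemma 4.1.** *There is a constant $\beta>0$ such that*

$$\|e^{\beta d/\delta}\nabla\omega\|+\delta^{-1}\|e^{\beta d/\delta}\omega\|\lesssim\delta^{-3/2}N.$$

*Proof.* For $0\le t\le h_*-\delta$, let $S_\pm$ be the strips $\{t<h<t+\delta\}$ at the two walls. Take $\vartheta\in C_c^\infty(t,t+\delta)$ of integral one, with $|\vartheta|\lesssim\delta^{-1}$ and $|\vartheta'|\lesssim\delta^{-2}$. On $S_\pm$ let $\bar\omega(x)=\int\omega\,\vartheta(h)|\partial_y\Psi|\,dy$. By (2.3),

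$$\pm\bar\omega'=\nu\,\partial_x\!\int\vartheta(h)\partial_x\omega\,dy-\nu\int\nabla(\vartheta(h))\cdot\nabla\omega\,dy .$$

Hence $\|\bar\omega_{\neq}\|_{L^2_x}\lesssim\delta^{1/2}\|\nabla\omega\|_{L^2(S_\pm)}$. With the Poincaré inequality in $y$, this gives

$$\|\omega-\bar\omega_0\|_{L^2(S_\pm)}\lesssim\delta\|\nabla\omega\|_{L^2(S_\pm)}.\tag{4.1}$$

Let $\chi$ equal $0$ on $\{h\le t\}$ and $1$ between the strips, and let it be linear in $h$ on each strip. Test (2.3) with $1-\chi$ near one wall. Since $\omega_0'(\pm1)=0$, we get $\int_{S_\pm}\nabla\chi\cdot\nabla\omega=0$. Testing with $\chi\omega$ and using (4.1) now gives

$$\int\chi|\nabla\omega|^2=-\sum_\pm\int_{S_\pm}(\omega-\bar\omega_0)\nabla\chi\cdot\nabla\omega\lesssim\int_{S_+\cup S_-}|\nabla\omega|^2 .$$

Let $E(t)$ be the integral of $|\nabla\omega|^2$ outside the regions $\{h<t\}$. We have shown that $E(t+\delta)\le\frac C{1+C}E(t)$. Iteration yields, for some $\beta>0$,

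$$\|\nabla\omega\|_{L^2(d>t)}\lesssim e^{-4\beta t/\delta}\|\nabla\omega\|\qquad(0\le t\le1).$$

This proves the bound for $\nabla\omega$. Since $\omega_0(0)=0$, it also gives $\|\omega(\cdot,0)\|_{L^2_x}\lesssim e^{-2\beta/\delta}\|\nabla\omega\|$. For $f$ vanishing on $y=0$, integration by parts gives

$$\|e^{\beta d/\delta}f\|\le\beta^{-1}\delta\|e^{\beta d/\delta}\partial_yf\|.\tag{4.2}$$

Applying this to $\omega-\omega(\cdot,0)$ completes the proof. $\square$

**Lemma 4.2.** *For $j=1,2$ and $d_0>0$,*

$$\|w\|_{L_x^\infty L^2_y}\lesssim\delta^{1/2}N,\qquad\|w\|_{L^\infty}\lesssim N,\qquad|\omega_0(\pm1)|\lesssim\delta^{-1}N,\tag{4.3}$$

$$\|\psi\|\lesssim\delta N,\qquad\|w^2\|\lesssim\delta^{3/4}N,\qquad\|\psi\|_{H^3(d>d_0)}\le C(d_0)\delta N,\tag{4.4}$$

$$\|d^{j/2}\partial_yw\|_{L^\infty_xL^2_y}\lesssim\delta^{(j-1)/2}N.\tag{4.5}$$

*Proof.* Lemma 4.1 and (4.2) give $\|\psi_0'\|\lesssim\delta^{1/2}N$ and $\|\psi_0\|\lesssim\delta^{3/2}N$. The Poincaré inequality in $x$ and elliptic regularity then give

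$$\|w\|+\|\partial_xw\|\lesssim\delta^{1/2}N,\qquad\|w\|_{H^2}\lesssim\delta^{-3/2}N.$$

The first and third bounds in (4.3) follow by Sobolev embedding and interpolation. For the second, Hölder's inequality gives

$$\sum_\xi\|w_\xi\|_{L^\infty}\lesssim\sum_\xi\|w_\xi\|^{3/4}\|w_\xi\|_{H^2_y}^{1/4}\lesssim(\|w\|+\|\partial_xw\|)^{3/4}\|w\|_{H^2}^{1/4}.$$

The Dirichlet Green's function of $\partial_y^2-\xi^2$ is bounded by $d(y')$. So $\|\psi_{\neq}\|\lesssim\delta^{3/2}\|e^{\beta d/\delta}\omega\|\lesssim\delta N$. The rest of (4.4) follows from $\|\partial_x\psi\|^2\le\|\psi\|\|\partial_x^2\psi\|$ and interior regularity.

Let $q=1-y^2$. Interpolation gives $\|\nabla w\|\lesssim\delta^{-1/2}N$, and Lemma 4.1 gives $\|q^j\Delta w\|\lesssim\delta^{j-3/2}N$. Integrating $q^2w\cdot\Delta w$ by parts, we obtain $\|q\nabla w\|\lesssim\delta^{1/2}N$. The Dirichlet $H^2$ estimate for $q^jw$ now yields

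$$\|\partial_y(q^j\partial_yw)\|\lesssim\delta^{j-3/2}N.$$

Finally, $e(x)=\int q^j|\partial_yw|^2dy$ satisfies

$$e=-\int w\cdot\partial_y(q^j\partial_yw)\,dy,\qquad e'=-2\int\partial_xw\cdot\partial_y(q^j\partial_yw)\,dy .$$

Thus $\sup e\lesssim\|e\|_{W^{1,1}}\lesssim\delta^{j-1}N^2$, which is (4.5). $\square$

### 4.2. Proof of Proposition 2.2

We treat the lower wall, where $d=1+y$, and put $V=-1-c$. The upper wall is handled by reflection.

**Step #1: Reduction to the Oseen system.** Let $v=\nabla^\perp\phi$. A direct computation gives $(b-Ve_1)\cdot\nabla\omega=\operatorname{curl}F_1$, where

$$F_1=(U+1)\partial_xw+U'w^2e_1-2\gamma\psi e_2+s\Big((v+w)\cdot\nabla w+\sum_jw^j\nabla v^j\Big).$$

Since $v^2$ and $w^2$ vanish on the wall,

$$|v^2|\le d\|\nabla v\|_{L_y^\infty},\qquad|w^2|\le d^{1/2}\|\partial_xw\|_{L^2_y}.$$

Also $\|v\|_{L^\infty}+\|\nabla v\|_{L^2_xL^\infty_y}\lesssim\epsilon$ and $|U+1|\lesssim d$. Lemma 4.2 therefore gives

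$$\|F_1\|_{L^2(d<2d_0)}\lesssim(d_0+\epsilon+\delta^{1/4})\delta^{1/2}N.$$

Let $\chi(y)$ equal $1$ for $d\le d_0$ and $0$ for $d\ge2d_0$. On the half plane $d>0$, set $\tilde w=\nabla^\perp(\chi\psi)$ and $\tilde\omega=\Delta(\chi\psi)$. In the equation for $\tilde\omega$, each term containing a derivative of $\chi$ has $L^2$ norm at most $C(d_0)\delta N$, by (4.4). Such a term is the $y$-derivative of a function of the same size supported in $d\le2d_0$. Thus

$$V\partial_x\tilde\omega-\nu\Delta\tilde\omega=\operatorname{curl}F,\qquad\|F\|\le\theta\delta^{1/2}N,\qquad\theta=C(d_0+\epsilon)+C(d_0)\delta^{1/4},\tag{4.6}$$

with $F$ supported in $d\le2d_0$. We can make $\theta$ as small as we wish.

On the wall, $\partial_y^2\phi_{\neq}=\zeta_{\neq}=0$. So (2.4) gives $\tilde w^1_{\neq}-\alpha\tilde\omega_{\neq}=-g_-$.

**Step #2: The linear layer.** The decaying solution $w^S=\nabla^\perp\psi^S$ with $F=0$, zero mean and this boundary condition is

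$$\psi^S_\xi=\frac{(e^{-md}-e^{-|\xi|d})\,g_{-,\xi}}{(m-|\xi|)(1+\alpha(m+|\xi|))},\qquad\omega_\xi^S=\frac{(m+|\xi|)\,g_{-,\xi}}{1+\alpha(m+|\xi|)}\,e^{-md}.\tag{4.7}$$

Here $m^2=\xi^2+i\xi V/\nu$ and $|\arg m|<\pi/4$, so $\delta|m|\approx|\xi|^{1/2}+\delta|\xi|$. Hardy's inequality gives $\|w_\xi^S\|\le2\|d\,\omega^S_\xi\|$. Consequently, mode $\xi$ contributes at most $C(\delta|m|)^{3/2}(1+\alpha|m|)^{-1}|g_{-,\xi}|$ to $N(w^S)$. Summing the squares,

$$N(w^S)\lesssim\frac\delta{\alpha+\delta}[g_-].\tag{4.8}$$

**Step #3: The remainder.** Let $z=\tilde w-w^S$ and $\varpi=\operatorname{curl}z$. The zero mode of (4.6) gives $\nu\varpi_0'=-F^1_0$. The nonzero modes solve

$$V\partial_xz-\nu\Delta z+\nabla p=F,\qquad z^2=0,\quad z^1=\alpha\partial_yz^1\ \text{ on }d=0.$$

Test with $\partial_xz$. The viscous term, including its boundary part, integrates to zero. Hence $|V|\|\partial_xz\|\le\|F\|$.

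Now write $\varpi_{\neq}=\varpi^D+\varpi^H$, where $\varpi^D$ vanishes on the wall and $\varpi^H$ is harmonic. Since $-\nu\Delta\varpi^D=\operatorname{curl}(F_{\neq}-V\partial_xz)$, we have $\nu\|\nabla\varpi^D\|\le2\|F\|$. The Robin condition reads

$$\Big(\alpha+\frac1{2|\xi|}\Big)\varpi^H_\xi\big|_{d=0}=-\int_{d>0}e^{-|\xi|d}\varpi_\xi^D\,dy.$$

It implies $\|\nabla\varpi^H\|\le\sqrt2\|\partial_x\varpi^D\|$ for every $\alpha\ge0$. Altogether, $N(z)\lesssim\theta N$.

Add the estimates for the two walls and use (4.4) in the interior. For small $\theta$ we obtain

$$N\lesssim\frac\delta{\alpha+\delta}[g].\tag{4.9}$$

Together with Lemma 4.2, this proves (2.7).

**Step #4: Dissipation.** Define the seminorm $\mathcal D$ by $\mathcal D(z)^2=\|\operatorname{curl}z\|^2+\alpha\|\operatorname{curl}z\|^2_{L^2(d=0)}$. We have $\|z\|\lesssim\delta^{1/2}N$ and $\|z\|_{H^2}\lesssim\theta\delta^{-3/2}N$. Interpolation, the trace inequality and (4.9) give

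$$\mathcal D(z)^2\lesssim\theta\,\frac{\alpha+\delta}{\delta^2}N^2\lesssim\frac{\theta[g]^2}{\alpha+\delta}.$$

In the same way, (4.8) shows that the linear layer with any mean-zero datum $f$ has $\mathcal D^2\lesssim[f]^2/(\alpha+\delta)$. We apply this to $f=g_--A\cos kx$.

For $|\xi|=k$ we have $m=(1\pm i)(2\delta_-)^{-1}(1+O(\delta))$. By (4.7), the layer with datum $A\cos kx$ has

$$\mathcal D^2=\frac{A^2}2\,\frac{\alpha+(2\operatorname{Re}m)^{-1}}{|\alpha+(m+k)^{-1}|^2}=\frac{A^2R_-}2(1+O(\delta)).$$

Finally $|\mathcal D_--\mathcal D(\tilde w)|\le C(d_0)\delta N$. The triangle inequality yields (2.8). $\square$

## 5. Nonlinear Estimates in the Interior

In this section we prove Proposition 2.3. We first let $\nu+\alpha\to0$ at fixed amplitude, and then let $a\to0$.

### 5.1. The inviscid limit

Taking $f=\zeta$ in (2.6) gives

$$\int\nabla(\zeta-U')\cdot\nabla\zeta=0,\tag{5.1}$$

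so $\|\nabla\zeta\|\lesssim1$. Testing (2.2) with $\rho e^{ikx}$ gives $|\lambda|+|\mu|\lesssim\|\zeta_{\neq}\|+\|\phi_{\neq}\|$. Hence

$$\|\phi_{\neq}\|_{H^3}\lesssim\|\nabla(\zeta-U')\|+\|\phi_{\neq}\|,\qquad\|\phi\|_{H^3}\lesssim\|\nabla(\zeta-U')\|+\|\phi\|.\tag{5.2}$$

Fix $a$, and take solutions in $\overline{\mathcal O}$ with $\nu_n+\alpha_n\to0$. Along a subsequence, the parameters and multipliers converge, and

$$\phi_n\rightharpoonup\phi\text{ in }H^3,\qquad\zeta_n\rightharpoonup\zeta\text{ in }H^1,\qquad\|\nabla(\zeta_n-U_n')\|\to\mathfrak e .$$

We call the result a *limit state* of amplitude $a$. By compact embedding, $\phi_n\to\phi$ in $C^1$ and $g_{\pm,n}\to g_\pm$ in $H^1$. By (2.7), $\Psi_n$ converges in $H^1$ to $\Psi=\int_0^y(U-c)+s\phi$, with a uniform Lipschitz bound.

A limit state satisfies (2.2), (5.2) and

$$\|\phi\|_{H^3}\le\epsilon,\quad\|\phi_{\neq}\|_{L^\infty}\le Ka,\quad\nabla^\perp\Psi\cdot\nabla\zeta=0,\quad|\phi_0'(\pm1)|\lesssim\|g_+\|_{H^1}+\|g_-\|_{H^1}.\tag{5.3}$$

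The last bound comes from (2.7) and the zero mode of (2.4).

The mean velocity $\bar U=\Psi_0'$ is within $O(\epsilon)$ of $U-c$ in $H^2\subset C^{1,1/2}$. It therefore has one zero $y_*$, which stays away from $\operatorname{supp}\rho$ and the walls, and $\bar U/(y-y_*)\approx1$. Subtract the constant $\Psi_0(y_*)$ from $\Psi$ and $\Psi_n$. Then

$$\Psi_0\approx(y-y_*)^2,\qquad|\Psi-\Psi_0|\le Ka,\qquad t_*:=\max_x\Psi(x,y_*)\le Ka .$$

Call $f$ *admissible* if $f=F_\pm(\Psi)$ for $\pm(y-y_*)\ge0$, where $F_\pm\in C^1$ equal a common constant on $(-\infty,t]$ for some $t>t_*$. For large $n$, the functions $f_n=F_\pm(\Psi_n)$ belong to $\mathcal V$ and satisfy $b_n\cdot\nabla f_n=0$. They converge to $f$ uniformly and in $W^{1,4}$.

Testing (2.6) with $f_n$ and using (5.1), we obtain

$$\int\nabla(\zeta-U')\cdot\nabla f=0,\qquad\|\nabla(\zeta-U')\|\le\mathfrak e\le\|\nabla(f-U')\|.\tag{5.4}$$

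If in addition $f\ge0$ vanishes near the walls, testing with $\zeta_nf_n$ gives

$$\int f|\nabla\zeta|^2\le-\int\zeta\,\nabla f\cdot\nabla\zeta.\tag{5.5}$$

### 5.2. The critical layer

**Lemma 5.1.** *As $a\to0$, uniformly over limit states,*

$$\mathfrak e+\|\phi\|_{H^3}+\Big\|\frac{\phi_{\neq}}a-s\varphi\cos kx\Big\|_{L^\infty}+\Big|\frac\lambda a-s\ell\Big|+\sum_\pm\Big\|\frac{g_\pm}a-s\varphi'(\pm1)\cos kx\Big\|_{H^1}\to0 .$$

*Proof.* Take any sequence of limit states with $a\to0$. It is enough to prove convergence along a subsequence. We may assume that $s$ and $\mathbf p$ converge, and we denote their limits by the same letters.

**Step #1: A first bound.** Along a subsequence, $y_*$ converges, and $\Psi$ converges in $C^1$ to a function $\Psi^\infty(y)$. The only critical point of $\Psi^\infty$ is $\lim y_*$. Any smooth function $j(y)$ that is constant near this point has the form $F_\pm(\Psi^\infty)$. The corresponding $f=F_\pm(\Psi)$ is admissible for small $a$, and tends to $j$ in $C^1$.

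Such functions $j$ approximate $U'$ in $H^1$, so (5.4) gives $\mathfrak e\to0$. By (5.2), $\phi_{\neq}\to0$ in $H^3$. The Gagliardo–Nirenberg inequality $\|\nabla f\|_{L^\infty}\lesssim\|f\|_{L^\infty}^{1/2}\|f\|_{H^3}^{1/2}$ now gives

$$e_a:=a^{-1/2}\|\nabla\phi_{\neq}\|_{L^\infty}\to0 .\tag{5.6}$$

**Step #2: Open streamlines.** By (5.6), $\partial_y\Psi$ has the sign of $y-y_*$ outside a strip $|y-y_*|\le Ce_a\sqrt a$. Inside this strip, $\Psi\le t_*+o(a)$.

Fix $\eta>0$. For small $a$, each level $t$ between $t_*+\eta a$ and the wall value is therefore a $C^1$ graph $y=y_\pm(x,t)$ on the corresponding side of $y_*$. On these graphs $\zeta=Z_\pm(\Psi)$, by (5.3). The first identity in (5.4), written in the coordinates $(x,\Psi)$, gives

$$Z_\pm'(t)=\pm\frac{2\gamma}{\mathcal G_\pm(t)},\qquad\mathcal G_\pm(t)=\int\frac{|\nabla\Psi|^2}{|\partial_y\Psi|}\big(x,y_\pm(x,t)\big)\,dx.\tag{5.7}$$

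Let $M$ be large and suppose that $r=|y-y_*|\ge M\sqrt a$. If $t$ is a value of $\Psi(\cdot,y)$, then $|y_\pm(x,t)-y|\lesssim a/r$ for all $x$. So $\mathcal G_\pm(t)=|\bar U(y)|+O(e_a\sqrt a+a/r)$, and

$$\zeta_{\neq}=\frac{2\gamma s\,\phi_{\neq}}{\bar U}+O\Big(\frac{e_aa^{3/2}}{r^2}+\frac{a^2}{r^3}\Big).\tag{5.8}$$

The integral of the error over $r\ge M\sqrt a$ is $O(ae_a+aM^{-2})$.

**Step #3: Energy near the critical level.** In (5.5), let $f=F(\Psi)$, with $F$ decreasing to the indicator function of $(-\infty,t]$. By (5.7),

$$\int_{\Psi<t}|\nabla\zeta|^2\le2\gamma\big(Z_+(t)-Z_-(t)\big)=2\gamma\int_{\Psi<t}\partial_y\zeta.\tag{5.9}$$

By Cauchy–Schwarz, both sides are at most $4\gamma^2|\{\Psi<t\}|\lesssim\sqrt{t+a}$. Introduce

$$Y=\frac{y-y_*}{\sqrt a},\qquad\hat\zeta=\frac{\zeta-Z_+(2Ka)}{\sqrt a}.$$

The function $\hat\zeta$ vanishes on the graph of $y_+(\cdot,2Ka)$. So (5.9) shows that it is bounded in $L^2_xH^1_Y(-M,M)$ for each $M$.

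**Step #4: Compactness.** Put $\hat\phi=\phi_{\neq}/a$. Steps #2 and #3 give

$$\Delta\hat\phi=W'\hat\phi+\mathcal R-\frac\rho a(\lambda\cos kx+\mu\sin kx),\qquad\|\mathcal R\|_{L^1_yL^2_x}\le C(M),\tag{5.10}$$

where

$$W(y)=\int_{-1}^y\frac{2\gamma s}{\bar U(y')}\,\mathbf 1_{|y'-y_*|\ge M\sqrt a}\,dy'.$$

We have

$$\frac1{\bar U}=\frac1{\bar U'(y_*)(y-y_*)}+O(|y-y_*|^{-1/2}),\tag{5.11}$$

and the removed interval is symmetric about $y_*$. Hence $|W|\lesssim1+|\log|y-y_*||$.

Testing (5.10) with $\rho e^{ikx}$ bounds $\lambda/a$ and $\mu/a$. Testing with $\hat\phi$ bounds $\|\nabla\hat\phi\|$, because $|\int W'\hat\phi^2|\le2K\|W\|\|\partial_y\hat\phi\|$.

Next write $W'\hat\phi=\partial_y(W\hat\phi)-W\partial_y\hat\phi$. Here $W\hat\phi$ is bounded in $L^3$, and $W\partial_y\hat\phi$ is bounded in $L^1_yL^2_x$. By the trace theorem, the latter space embeds in $W^{-1,3}$. Thus $\hat\phi$ is bounded in $W_0^{1,3}$. Along a subsequence, it converges to some $\hat\phi^\infty$ uniformly and weakly in $H^1$.

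Near the walls, $\Delta\partial_x\hat\phi=sZ_\pm'(\Psi)\partial_x\hat\phi$ with $Z_\pm'$ bounded. So $\partial_x\hat\phi$ is bounded in $H^2$ there. It follows that $g_\pm/a$ is bounded in $H^{3/2}$ and converges to $\partial_y\hat\phi^\infty(\cdot,\pm1)$ in $H^1$.

By (5.3), $\phi_0'(\pm1)\to0$. Also $\|\phi_0'''\|\le\mathfrak e\to0$ and $\phi_0(0)=0$. Therefore $\phi\to0$ in $H^3$ and $y_*\to y_c$. By (5.11),

$$W\to s\,\mathrm{p.v.}\!\int_{-1}^y\frac{2\gamma}{U-c}\quad\text{in }L^2.\tag{5.12}$$

**Step #5: The inner vorticity is odd.** Let

$$\mathcal A(x)=s\hat\phi^\infty(x,y_c),\qquad\hat t=\max\mathcal A,\qquad H=\tfrac12U'(y_c)Y^2+\mathcal A(x).$$

By Step #4 and (5.6), $\Psi/a\to H$ and $\partial_Y(\Psi/a)\to\partial_YH$ locally uniformly. Also $t_*/a\to\hat t$. Let $\hat\zeta^\infty$ be a weak limit of $\hat\zeta$. It is continuous in $Y$ for almost every $x$.

On $\{H>\hat t,\ \pm Y>0\}$, (5.7) gives $\hat\zeta^\infty=\hat Z_\pm(H)$, where

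$$\hat Z_\pm'(t)=\pm2\gamma\Big(\int\sqrt{2U'(y_c)(t-\mathcal A)}\,dx\Big)^{-1}.$$

So $\hat Z_++\hat Z_-$ is a constant, say $2Z_*$.

Now let $\vartheta\in C_c^1(-\infty,\hat t)$. By (5.3), the integral $\int\hat\zeta\,\vartheta(\Psi/a)\,\partial_Y(\Psi/a)\,dY$ does not depend on $x$. For small $a$, its integrand vanishes for $x$ near a maximum point of $\mathcal A$. In the limit,

$$\int\hat\zeta^\infty\,\vartheta(H)\,Y\,dY=0\qquad\text{for almost every }x.$$

Since $\vartheta$ is arbitrary, $\hat\zeta^\infty$ is even in $Y$ on $\{H<\hat t\}$.

By continuity in $Y$, we get $\hat Z_+(t)-\hat Z_-(t)\to0$ as $t\downarrow\hat t$. This holds also when $\{H<\hat t\}$ is empty. Pass to the limit in (5.9) at level $at$, and then let $t\downarrow\hat t$. We find that $\partial_Y\hat\zeta^\infty=0$ on $\{H<\hat t\}$, so $\hat\zeta^\infty=Z_*$ there.

Thus $\hat\zeta^\infty-Z_*$ is odd in $Y$ everywhere. For any smooth $f$, it follows that

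$$\frac1a\int_{|y-y_*|<M\sqrt a}\zeta_{\neq}f\ \to\ \int\!\!\int_{-M}^M\hat\zeta^\infty_{\neq}\,f(x,y_c)\,dY\,dx=0.\tag{5.13}$$

**Step #6: Conclusion.** Pass to the limit in (5.10), using (5.8), (5.12) and (5.13). Then let $M\to\infty$. With $(\hat\lambda,\hat\mu)=\lim(\lambda,\mu)/a$, we obtain

$$-\Delta\hat\phi^\infty+s\,\mathrm{p.v.}\frac{2\gamma\hat\phi^\infty}{U-c}=\rho\,(\hat\lambda\cos kx+\hat\mu\sin kx),\qquad\int\rho\,\hat\phi^\infty e^{ikx}=\frac s2 .$$

Here $\hat\phi^\infty\in H_0^1$ has zero mean in $x$. Proposition 2.1(2), applied to each Fourier mode, gives $\hat\phi^\infty=s\varphi\cos kx$ and $\hat\lambda=s\ell$. $\square$

### 5.3. Proof of Proposition 2.3

For fixed $a$, every sequence of solutions in $\overline{\mathcal O}$ with $\nu+\alpha\to0$ has a subsequence converging to a limit state. Lemma 5.1 and (5.2) therefore give the bounds on $\phi$ and $\lambda$ in (2.9). Since $\delta\|g_\pm\|_{H^{3/2}}\lesssim\delta$, they also give

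$$[g_\pm-sa\varphi'(\pm1)\cos kx]=a\,o(1).$$

The bounds on $w$ follow from (2.7). We may now apply (2.8) with arbitrarily small $\eta$. For $s=1$ this yields

$$\mathcal D_\pm^2=\tfrac12a^2R_\pm\big(\varphi'(\pm1)^2+o(1)\big).\tag{5.14}$$

It remains to relate dissipation to drag. Let $s=1$. On a wall region $\{h\le h_*\}$ we have $\Theta=\Delta\Psi$. Choose a smooth $F$ such that $F'(\Psi)=1$ for $h\le h_*/2$ and $F(\Psi)=0$ near $h=h_*$. Testing $b\cdot\nabla\Theta=\nu\Delta\Theta$ with $F(\Psi)$ on this region gives

$$\int_{y=\pm1}\Theta\,\partial_n\Psi=\int_{y=\pm1}F(\Psi)\,\partial_n\Theta+\int F'(\Psi)\Theta^2+\int F''(\Psi)|\nabla\Psi|^2\Theta .$$

The first term on the right is $O(1)$, because $\Theta_0'(\pm1)=2\gamma$. The last is $O(1)$ by (2.7). On the wall, (2.4) gives $\partial_n\Psi=1\mp c+\alpha U'-\alpha\Theta$. Since $\Theta=\omega+\zeta$ and $\zeta$ is bounded in $H^1$, we conclude that

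$$\big(1\mp c+\alpha U'(\pm1)\big)\Theta_0(\pm1)=\mathcal D_\pm^2+O(1+\mathcal D_\pm).$$

For fixed $a$, we have $a^2R_\pm\to\infty$ as $\nu+\alpha\to0$. So (5.14) implies (2.10). $\square$
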